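\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sh}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\RR}{\mathcal{R}}

\title[Exact invisibility in smooth isotropic media]{On exact invisibility for the time-harmonic Maxwell equations in smooth isotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a perfectly conducting ball can be made exactly invisible at a fixed frequency by a coating which is smooth, isotropic and lossless, and which tends to the vacuum faster than any power of the distance. The same holds for every smooth, lossless, radial body. Thus uniqueness fails in the Schwartz class for the inverse scattering problem at fixed frequency. We also obtain transparent Schwartz potentials for the Schr\"odinger equation in dimension three.
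\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\varepsilon$ and $\mu$ be positive scalar functions, the permittivity and the permeability of a lossless isotropic medium, in units where both equal $1$ in the vacuum. Fields of frequency $\omega>0$ satisfy
\begin{equation}\label{eq:maxwell}
\nabla\times E=i\omega\mu H,\qquad \nabla\times H=-i\omega\varepsilon E .
\end{equation}
The medium is probed by the plane waves $E^i=e^{i\omega\theta\cdot x}e$, $H^i=\theta\times E^i$, with $\theta\in S^2$ and $e\cdot\theta=0$. We call a function \textit{rapidly decreasing} if it and all its derivatives are $O(|x|^{-N})$ at infinity for every $N$. We call the medium \textit{invisible} at frequency $\omega$ if, for every plane wave, \eqref{eq:maxwell} has a solution for which $E-E^i$ and $H-H^i$ are rapidly decreasing. The scattering amplitude then vanishes for all directions and polarizations.

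Suppose that $\varepsilon-1$ and $\mu-1$ are compactly supported. Then the scattering amplitude determines the Cauchy data on a large sphere. Caro and Zhou proved in \cite{CZ} that these data determine continuously differentiable coefficients. Hence the vacuum is the only invisible medium in that class. Uniqueness theorems of this kind are the reason why perfect cloaking with regular isotropic materials is regarded as impossible (compare \cite{WH}). We ask whether this remains true when the medium approaches the vacuum very fast, without being equal to it outside a ball.

It does not. Let $B_a=\{|x|<a\}$. By a \textit{core} of radius $a$ we mean one of the following.
\begin{itemize}
\item[(i)] A perfectly conducting ball. Then \eqref{eq:maxwell} is posed in $\Omega=\R^3\setminus\overline{B_a}$, with $x\times E=0$ on $\partial B_a$.
\item[(ii)] A pair of given positive radial coefficients in $C^\infty(\overline{B_a})$. Then \eqref{eq:maxwell} is posed in $\Omega=\R^3$.
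\end{itemize}

\begin{theorem}\label{th:main}\sl
Let $\omega>0$ and $0<a<b$, and fix a core of radius $a$. There exist positive radial functions $\varepsilon,\mu\in C^\infty(\overline\Omega)$, extending the given ones in case {\rm(ii)}, such that $\varepsilon-1$ and $\mu-1$ are rapidly decreasing and the resulting medium is invisible at frequency $\omega$. Given $N\in\N$ and $\delta_0>0$, one can also require
\[
|x|^N\big(|\partial^\alpha(\varepsilon-1)(x)|+|\partial^\alpha(\mu-1)(x)|\big)\le\delta_0,\qquad |x|\ge b,\quad|\alpha|\le N .
\]
\end{theorem}

In case (i), anything placed inside the conducting sphere is hidden, and the sphere itself cannot be detected. Case (ii) shows that smooth isotropic media which differ from the vacuum by Schwartz functions are not determined by their scattering amplitude at a fixed frequency. The method also applies to the Schr\"odinger equation.

\begin{theorem}\label{th:scalar}\sl
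For every $\omega>0$ there is a non-zero real radial potential $V\in\sh(\R^3)$ with the following property. For each $\theta\in S^2$, the equation $-\Delta\psi+V\psi=\omega^2\psi$ has a solution with $\psi-e^{i\omega\theta\cdot x}\in\sh(\R^3)$.
\end{theorem}

The coating depends on $\omega$, both coefficients vary, and the contrast in the layer $a<|x|<b$ is finite but need not be small. By \cite{CZ}, the tail cannot be dispensed with in case (ii) unless the core is the vacuum. The decay in Theorem \ref{th:scalar} cannot be exponential, by Novikov's uniqueness theorem \cite{No}. We do not determine the optimal rate.

Uniqueness for \eqref{eq:maxwell} with compactly supported perturbations goes back to Colton and P\"aiv\"arinta \cite{CP} and to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}. Pichler \cite{Pi} extended the theorem of \cite{CZ} to Lipschitz coefficients. For the related Calder\'on problem, uniqueness has recently been shown to fail for bounded measurable conductivities \cite{OAI} and for conductivities of low fractional regularity \cite{CJLT}. Those examples rest on the failure of unique continuation, which plays no role here.

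The exact cloaks of transformation optics \cite{PSS,GKLU1} are anisotropic and singular. Regular approximate cloaks for Maxwell's equations were studied by Liu and Zhou \cite{LZ}. Isotropic approximate cloaks were obtained through homogenization by Greenleaf, Kurylev, Lassas and Uhlmann \cite{GKLU2} for scalar waves, and by Ghosh and Tarikere \cite{GT} for Maxwell's equations. Ammari, Kang, Lee, Lim and Yu \cite{AKLLY} used layered coatings to suppress finitely many scattering coefficients of a conducting ball. These regular constructions leave a scattered wave that is small but not zero.

Transparent potentials in dimension three are known from the work of Newton \cite{Ne} and Sabatier \cite{Sa}, but they decay only like $|x|^{-3/2}$. The closest predecessor of our results is due to Grinevich and Novikov \cite{GN}, who constructed radial transparent Schwartz potentials in dimension two by the $\overline\partial$-method. We know of no earlier example in the Schwartz class in dimension three, for either equation.

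Our coating has two parts. The inner layer is an approximate cloak, built by a change of variables followed by lamination. This idea is taken from the papers cited above. The outer part is a small tail that cancels the remaining scattering in all angular momenta at once.

The first Born approximation sees the Fourier transform of a potential only in the ball $|\xi|\le2\omega$, so the linearized problem for the tail is solvable. The difficulty lies at the boundary of this ball, which corresponds to backscattering. There, an error in angular momentum $\ell$ has to be corrected at distance $\ell^2$, and this loss uses up the quadratic gain of an iteration. We overcome it by splitting the tail in two. One piece has its spectrum near or beyond the boundary of the ball, and the other decays faster. Two interactions with the first piece cannot produce backscattering through a propagating intermediate wave. As a consequence, the nonlinear terms are strictly more regular than the data.

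Section \ref{sec:aux} reduces \eqref{eq:maxwell} to two radial Schr\"odinger equations. Section \ref{sec:formula} gives a formula for their phase shifts. The two parts of the coating are prepared in Section \ref{sec:coating}, and the theorems are proved in Section \ref{sec:proof}. The appendix collects the facts on special functions that we use.

\section{An auxiliary Schr\"odinger equation}\label{sec:aux}

In this section we separate variables and show that two scalar potentials may be used as unknowns in place of $\varepsilon$ and $\mu$. After a dilation we assume $\omega=1$. We write $r=|x|$ and $\lambda=\ell(\ell+1)$, identify radial functions with functions of $r$, and set
\[
[q]_n=\sup_{r}\,(1+r)^n|q(r)| .
\]

Let $X_{\ell m}=\lambda^{-1/2}x\times\nabla Y_{\ell m}$, $\ell\ge1$, be the vector spherical harmonics. If
\begin{equation}\label{eq:ode}
u'=\mu p,\qquad p'=\Big(\frac{\lambda}{\mu r^2}-\varepsilon\Big)u,
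\end{equation}
then $E=r^{-1}uX_{\ell m}$ and $H=(i\mu)^{-1}\nabla\times E$ solve \eqref{eq:maxwell}. These are the modes of type $\sigma=1$. The modes of type $\sigma=2$ have $H=r^{-1}uX_{\ell m}$, with $\varepsilon$ and $\mu$ interchanged in \eqref{eq:ode}.

For each $\ell$ and $\sigma$, the core prescribes a real line of admissible values $(u,p)(a)$. In case (i) it is $u=0$ for $\sigma=1$ and $p=0$ for $\sigma=2$. In case (ii) it is spanned by the solution regular at the origin. From \eqref{eq:ode},
\begin{equation}\label{eq:mono}
(up)'=\mu p^2+\Big(\frac{\lambda}{\mu r^2}-\varepsilon\Big)u^2 .
\end{equation}
Thus $up$ is strictly increasing wherever $\lambda>\varepsilon\mu r^2$. In particular, $up\ge0$ on the admissible line for all large $\ell$.

Set $y_1=\mu^{-1/2}-1$ and $y_2=\varepsilon^{-1/2}-1$. For a mode of type $\sigma$, the Liouville substitution $w=(1+y_\sigma)u$ gives
\begin{equation}\label{eq:schr}
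-w''+\Big(\frac{\lambda}{r^2}+q_\sigma\Big)w=w,
\end{equation}
where the potentials $q_1,q_2$ are defined by
\begin{equation}\label{eq:y}
y_\sigma''=(1+y_\sigma)\big(q_\sigma-1+(1+y_1)^{-2}(1+y_2)^{-2}\big),\qquad\sigma=1,2 .
\end{equation}
We will choose $q_1$ and $q_2$ and then solve \eqref{eq:y}. Define the moments
\[
m(q)=\int_b^\infty q(r)\,(1,\ r,\ \cos2r,\ \sin2r)\dd r\in\R^4 .
\]

\begin{lemma}\label{lem:y}\sl
Let $n\ge5$, and let $q=(q_1,q_2)$ be smooth, real, zero on $[0,b]$, and such that $[q]_n$ is small. Then \eqref{eq:y} has a solution $y=(y_1,y_2)$ on $[b,\infty)$ with $[y]_{n-2}+[y']_{n-2}\le C[q]_n$. The vector $\Gamma(q)=(y(b),y'(b))\in\R^4$ depends continuously on $q$ in the norm $[\,\cdot\,]_n$, and
\[
\Gamma(q)=L\big(m(q_1),m(q_2)\big)+O([q]_n^2)
\]
for a fixed linear map $L$ from $\R^8$ onto $\R^4$. If $q$ is rapidly decreasing, so is $y$. If $\Gamma(q)=0$, the extension of $y$ by zero to $r<b$ is smooth.
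\end{lemma}

\begin{proof}
Write \eqref{eq:y} as $y_\sigma''+2(y_1+y_2)=F_\sigma$, where $F_\sigma=q_\sigma+O(|y|^2+|y||q|)$. We solve
\[
(y_1+y_2)(r)=\int_r^\infty\frac{\sin2(s-r)}2\,(F_1+F_2)\dd s,\qquad
(y_1-y_2)(r)=\int_r^\infty(s-r)(F_1-F_2)\dd s .
\]
The integrals are bounded from $[\,\cdot\,]_n$ to $[\,\cdot\,]_{n-2}$, and $2(n-2)\ge n$. The contraction principle gives the solution, its bound and its continuity. The terms linear in $q$ give $L$, which is visibly onto.

If $q$ is rapidly decreasing and $[y]_k<\infty$ with $k\ge3$, the same formulas give $[y]_{2k-2}+[y']_{2k-2}<\infty$. Iterating and differentiating \eqref{eq:y} shows that $y$ is rapidly decreasing. The last assertion is uniqueness for \eqref{eq:y} on $r\le b$, where $q=0$.
\end{proof}

\section{An integral formula}\label{sec:formula}

Here we express the phase shifts of \eqref{eq:schr} in terms of the potential and estimate their nonlinear part. Let $f=f_\ell$ and $g=g_\ell$ be the Riccati--Bessel functions of Appendix \ref{apx}. Put $c=(a+b)/2$ and $\tau=c/b<1$.

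The medium will be the vacuum for $c\le r\le b$. There the admissible solution will be a multiple of $F=f_\ell+t_\ell g_\ell$, for some real $t_\ell$. We call the sequence $t$ \textit{$\delta$-small} if
\begin{equation}\label{eq:small}
|t_\ell|\,\big(f_\ell(b)^2+g_\ell(b)^2\big)\le\delta\tau^\ell\qquad\text{for all }\ell .
\end{equation}
By \eqref{A:mod}, $|t_\ell g(r)|$ and $|t_\ell g(r)g(s)|$ are then at most $\delta\tau^\ell$ for $r,s\ge b$. Throughout this section $t$ is $\delta$-small, $q$ is real and vanishes on $[0,b]$, and
\begin{equation}\label{eq:hyp}
\delta\le\min(1,b),\qquad\int_0^\infty(1+r)^2|q|\dd r\le\frac14 .
\end{equation}

Let $K$ be the integral operator on $(0,\infty)$ with kernel $f(\min(r,s))\,g(\max(r,s))$. Let $K^t$ be the operator on $[b,\infty)$ obtained by replacing $f$ with $F$. Put $h(r)=\min(1,2r/\ell)$, with $h=1$ if $\ell=0$, and
\[
\|w\|_A=\sup_r\frac{|w(r)|}{r\,h(r)^A} .
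\]
The weight records that a wave of angular momentum $\ell$ barely enters the region $r\ll\ell$. By \eqref{A:f} and \eqref{A:K}, for $0\le A\le\ell/2$ and $k\ge0$,
\begin{equation}\label{eq:K}
\|K(qw)\|_A\le\|w\|_{A+k}\int_0^\infty r|q|h^k\dd r .
\end{equation}
This inequality does not require $q$ to vanish on $[0,b]$. Also, $\|f\|_A\le1$ if $A=0$ or $0\le A\le\ell/2-1$.

It follows that $w\mapsto K^t(qw)$ has norm at most $1/2$ for $\|\cdot\|_0$. So there is a unique solution $w=w_\ell$ on $[b,\infty)$ of
\begin{equation}\label{eq:LS}
w=F-K^t(qw),\qquad\|w\|_0<\infty .
\end{equation}
It solves \eqref{eq:schr} with potential $q$, and $(w,w')(b)$ is a multiple of $(F,F')(b)$. At infinity,
\begin{equation}\label{eq:T}
w=f+T_\ell\,g+o(1),\qquad T_\ell=t_\ell-\int_b^\infty Fqw\dd r .
\end{equation}
Thus $T_\ell$ is the tangent of the phase shift. Define
\[
B_\ell(q)=\int_0^\infty qf^2\dd r,\qquad
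C_\ell(q,\tilde q)=\int_0^\infty qf\,K(\tilde qf)\dd r,\qquad
N_\ell=T_\ell+B_\ell(q).
\]

\begin{proposition}\label{prop:N}\sl
Let $n\ge4$ and assume \eqref{eq:small} and \eqref{eq:hyp}. Suppose that $q=q^\sharp+q^\flat$ with $[q^\sharp]_{2n}+[q^\flat]_{3n}\le\eta$. Then
\begin{align*}
|C_\ell(q^\sharp,q^\sharp)|&\le C\eta^2(1+\ell)^{8-4n},\\
|N_\ell-C_\ell(q^\sharp,q^\sharp)|&\le C(\delta+\eta^2+\eta^3)(1+\ell)^{8-5n},
\end{align*}
where $C$ depends only on $n$, $a$ and $b$.
\end{proposition}

\begin{proof}
Write $Kq$ for the operator $w\mapsto K(qw)$, and let $w^0=(I+Kq)^{-1}f$. The kernels of $K^t$ and $K$ differ by $t_\ell g(r)g(s)$. Hence, on $[b,\infty)$,
\begin{equation}\label{eq:w0}
\|w-w^0\|_0\le C\delta\tau^\ell .
\end{equation}
Therefore $T_\ell=-\int fqw^0+O(\delta\tau^\ell)$, and expanding $w^0$ gives
\[
N_\ell=C_\ell(q,q)-\int_0^\infty fq\,(Kq)^2w^0\dd r+O(\delta\tau^\ell).
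\]
For any function $v$ and $k\geq0$ put
\[
I_k(v)=\int_0^\infty(1+r)^2|v|h^k\dd r\le C_k[v]_{k+4}(1+\ell)^{-k}.
\]
If $\ell\ge2(k+k')+2$, then \eqref{eq:K} gives $|C_\ell(v,v')|\le I_k(v)I_{k'}(v')$. We use the exponent $2n-4$ for $q^\sharp$ and $3n-4$ for $q^\flat$. This proves the first estimate. It also bounds the three other terms of $C_\ell(q,q)$ by $C\eta^2(1+\ell)^{8-5n}$.

For the cubic term let $k=2n-4$ and $\ell\ge6k+2$. By \eqref{eq:K} and \eqref{eq:hyp}, $\|w^0\|_{3k}\le2$. Two applications of \eqref{eq:K} give $\|(Kq)^2w^0\|_k\le2I_k(q)^2$. So the cubic term is at most $2I_k(q)^3\le C\eta^3(1+\ell)^{12-6n}$, and $12-6n\le8-5n$.

For the finitely many remaining $\ell$, use the same bounds with all exponents equal to zero.
\end{proof}

\section{The construction of the coating}\label{sec:coating}

We first construct the inner layer. We then prepare the spaces and estimates needed for the tail.

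\subsection{The inner layer.}

\begin{proposition}\label{prop:layer}\sl
For every $\delta>0$, the core can be surrounded by smooth positive radial coefficients, equal to $1$ for $r\ge c$, for which both sequences $(t^\sigma_\ell)_{\ell\ge1}$, $\sigma=1,2$, are $\delta$-small.
\end{proposition}

\begin{proof}
A vacuum solution with values $(u,p)$ at some radius is a multiple of $f+tg$, where at that radius
\begin{equation}\label{eq:t}
t=-\frac{f'u-fp}{g'u-gp},
\end{equation}
provided the denominator is not zero. For large $\ell$, the numbers $f$, $f'$, $g$ and $-g'$ are positive at $r=c$. If $up\ge0$ there, then $|t|\le\max(f/g,f'/|g'|)$. By \eqref{A:asym}, the left side of \eqref{eq:small} is then at most $C\tau^{2\ell}$. So there is $\ell_1$, independent of the medium in $r<c$, such that
\begin{equation}\label{eq:crit}
\ell\ge\ell_1\ \text{ and }\ (up)(c)\ge0\quad\Longrightarrow\quad\text{\eqref{eq:small} holds for this }\ell .
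\end{equation}
Enlarge $\ell_1$ so that, for $\ell\ge\ell_1$, we have $\lambda>c^2$ and $up\ge0$ on the admissible lines at $r=a$.

Now impose the admissible lines at a small radius $\rho<a$ instead of $a$, with vacuum outside. For fixed $\ell\ge1$ and a fixed line, \eqref{eq:t} and \eqref{A:asym} show that $t\to0$ as $\rho\to0$. Fix $\rho$ so that \eqref{eq:small} holds strictly for $\ell<\ell_1$ and both types. For $\ell\ge\ell_1$, this auxiliary problem has $(up)(c)>0$ by \eqref{eq:mono}.

Let $\Phi:[a,c]\to[\rho,c]$ be the increasing affine bijection, and let $\kappa>1$ be its slope. If $U$ solves the vacuum equation on $[\rho,c]$, then $(u,p)=(U,U')\circ\Phi$ solves
\begin{equation}\label{eq:limit}
u'=\kappa p,\qquad p'=\Big(\frac{\lambda\kappa}{\Phi^2}-\kappa\Big)u .
\end{equation}
Since $0<\Phi(r)<\kappa r$, the function $\gamma=(1-(\Phi/\kappa r)^4)^{1/2}$ is smooth on $[a,c]$, with values in $(0,1)$. Set
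\[
\varepsilon_j=\mu_j=\kappa\,(1+\gamma(r)\cos jr).
\]
As $j\to\infty$, these functions converge weakly-$*$ to $\kappa$. Their reciprocals converge weakly-$*$ to $\kappa^{-1}(1-\gamma^2)^{-1/2}=\kappa r^2/\Phi^2$.

Modify $\varepsilon_j$ and $\mu_j$ within distance $1/j$ of the endpoints, so that they join smoothly to the core and to the vacuum. We keep upper and lower bounds that are independent of $j$, and the limits do not change. The coefficients of \eqref{eq:ode} thus converge weakly-$*$ to those of \eqref{eq:limit}, for both types. By the Arzel\`a--Ascoli theorem, the solutions with given values at $r=a$ converge uniformly for each $\ell$.

Choose $\ell_2\geq\ell_1$ so that $\lambda>\varepsilon_j\mu_jr^2$ on $[a,c]$ for all $j$ and all $\ell\ge\ell_2$. For these $\ell$, \eqref{eq:small} follows from \eqref{eq:mono} and \eqref{eq:crit}. Now take $j$ large. Convergence gives \eqref{eq:small} for $\ell<\ell_1$. It also gives $(up)(c)>0$ for $\ell_1\le\ell<\ell_2$, and \eqref{eq:crit} applies again.
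\end{proof}

\subsection{The linearized problem for the tail.}
Let $D=\{\xi\in\R^3:|\xi|\le2\}$ and $D'=\{|\xi|\le1.95\}$. To a sequence $(s_\ell)_{\ell\ge0}$ we associate the radial function
\[
\A[s](\xi)=\sum_{\ell\ge0}(2\ell+1)\,s_\ell\,P_\ell(1-|\xi|^2/2),\qquad\xi\in D .
\]
By the orthogonality of the Legendre polynomials, $\A[s]$ determines $s$. With $\widehat q(\xi)=\int e^{-i\xi\cdot x}q(|x|)\dd x$, the addition formula \eqref{A:add} gives
\begin{equation}\label{eq:born}
\A[B(q)]=\frac1{4\pi}\,\widehat q\,\big|_D .
\end{equation}
Let $Y_n$ be the Banach space of real radial functions on $D$ with finite norm
\[
\|\varphi\|_{Y_n}=\|\varphi\|_{C^{2n}(D)}+\|\varphi\|_{C^{3n}(D')} .
\]
The inclusion $Y_{n+1}\subset Y_n$ is compact. Let $\sh_b$ denote the space of real radial Schwartz functions on $\R^3$ that vanish for $r\le b$.

\begin{lemma}\label{lem:R}\sl
There is a linear operator $\RR$ with the following properties for all $n\ge4$ and $\varphi\in Y_n$. The function $q=\RR\varphi$ is smooth, real and radial, it vanishes for $r\le b$, and $\A[B(q)]=\varphi$. Moreover $q=q^\sharp+q^\flat$, where $\widehat{q^\sharp}$ is supported in $1.9\le|\xi|\le3$ and
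\[
[\partial_r^jq^\sharp]_{2n}+[\partial_r^jq^\flat]_{3n}\le C_{n,j}\|\varphi\|_{Y_n},\qquad j\ge0 .
\]
In particular, $\RR\varphi\in\sh_b$ if $\varphi\in C^\infty(D)$.
\end{lemma}

\begin{proof}
Extend $\varphi$ in the radial variable by Seeley's operator \cite{Se}, which is bounded on every $C^k$. Cut it off to obtain $\tilde\varphi$, supported in $|\xi|\le3$. Define $q^0$ by $\widehat{q^0}=4\pi\tilde\varphi$. Let $\psi$ be a smooth radial function, equal to $1$ for $|\xi|\le1.9$ and supported in $D'$. Put $\widehat{q^\sharp}=(1-\psi)\widehat{q^0}$. Integration by parts gives the stated bounds for $q^\sharp$, and for $q^0-q^\sharp$ in place of $q^\flat$.

It remains to remove $q^0$ from $B_b$ without changing its Fourier transform on $D$. We use the uncertainty principle, in the spirit of \cite{AB}. Let $\chi\in C_0^\infty(\R^3)$ be radial, with $0\le\chi\le1$ and $\chi=1$ on $B_b$. Let $\Pi$ be a radial Fourier multiplier whose symbol is in $C_0^\infty$, takes values in $[0,1]$, and equals $1$ on $D$.

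The operator $\Pi\chi$ is compact on $L^2$. If $\Pi\chi v=v$, then $\|\Pi\chi v\|=\|\chi v\|$. Thus both $\chi v$ and its Fourier transform have compact support, and so $v=0$. By the Fredholm alternative we may define $v=(I-\Pi\chi)^{-1}q^0$. Set
\[
q=(1-\chi)v=q^0-(I-\Pi)\chi v .
\]
The first expression vanishes on $B_b$. The second shows that $\widehat q=\widehat{q^0}$ on $D$. Since $v=q^0+\Pi\chi v$ has bounded spectrum, every Schwartz seminorm of $(I-\Pi)\chi v$ is bounded by a multiple of $\|q^0\|_{L^2}$. We include this term in $q^\flat$.
\end{proof}

The next lemma will allow us to impose $\Gamma(q)=0$. It uses that Maxwell's equations have no modes with $\ell=0$.

\begin{lemma}\label{lem:moments}\sl
The map $m$ sends $\{q\in\sh_b:B_\ell(q)=0\text{ for all }\ell\ge1\}$ onto $\R^4$.
\end{lemma}

\begin{proof}
Suppose that $Z=c_1+c_2r+c_3\cos2r+c_4\sin2r$ satisfies $\int Zq\dd r=0$ on this space. We must show that $Z=0$.

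For real $\phi\in C_0^\infty(b,\infty)$, the function $\phi-\RR(\widehat\phi|_D/4\pi)$ belongs to the space, by \eqref{eq:born}. Hence $\int Z\phi\dd r$ is a linear functional of $\widehat\phi|_D$ that is continuous in $C^{12}(D)$. It therefore equals $\langle S,\widehat\phi\rangle$ for a radial distribution $S$ with compact support. This means that $Z=4\pi r^2\widehat S$ for $r>b$.

Since $\widehat S$ is an even entire function of $r$, $Z$ is even and vanishes at $0$. So $Z=c_1(1-\cos2r)=2c_1f_0^2$. Finally, $q=\RR1$ belongs to the space and has $B_0(q)=1$. Thus $c_1=0$.
\end{proof}

By Lemmas \ref{lem:y} and \ref{lem:moments}, we may fix linear maps $e_1,e_2:\R^4\to\sh_b$ such that
\begin{equation}\label{eq:e}
B_\ell(e_\sigma(z))=0\quad(\ell\ge1),\qquad L\big(m(e_1(z)),m(e_2(z))\big)=z .
\end{equation}

\subsection{The gain of regularity.}
The following estimate is the main step of the proof.

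\begin{proposition}\label{prop:gain}\sl
Let $n\ge15$. Under the hypotheses of Proposition \ref{prop:N}, assume also that $\widehat{q^\sharp}$ is supported in $1.9\le|\xi|\le3$. Then
\[
\|\A[N]\|_{Y_{n+1}}\le C(\delta+\eta^2+\eta^3).
\]
The same bound holds if $N_0$ is replaced by $0$.
\end{proposition}

\begin{proof}
By \eqref{A:P}, a sequence of size $(1+\ell)^{8-5n}$ has its image under $\A$ bounded in $C^{2n+2}(D)$. A sequence of size $(1+\ell)^{8-4n}$ has its image bounded in $C^{3n+3}(D')$. Indeed, the relevant series are $\sum\ell^{13-n}$ and $\sum\ell^{12-n}$. By Proposition \ref{prop:N}, it only remains to bound
\[
W=\A[C(q^\sharp,q^\sharp)]
\]
in $C^{2n+2}$ on the shell $\sqrt3\le|\xi|\le2$. The term with $\ell=0$ is a constant, so the last assertion will follow as well.

Let $G(z)=\cos|z|/(4\pi|z|)$, whose Fourier transform is $\mathrm{p.v.}\,(|p|^2-1)^{-1}$. For $\theta,\theta'\in S^2$ and $\xi=\theta'-\theta$, the expansions \eqref{A:G} and \eqref{A:plane} give
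\begin{align*}
4\pi W(\xi)&=\iint e^{-i\theta'\cdot x}q^\sharp(x)\,G(x-y)\,q^\sharp(y)e^{i\theta\cdot y}\dd x\dd y\\
&=(2\pi)^{-3}\,\mathrm{p.v.}\!\int\frac{\widehat{q^\sharp}(\theta'-p)\,\widehat{q^\sharp}(p-\theta)}{|p|^2-1}\dd p .
\end{align*}
On the shell, $|\theta+\theta'|^2=4-|\xi|^2\le1$. Wherever the numerator is not zero, we therefore have $|p|\le4$ and
\[
7.22\le|p-\theta|^2+|p-\theta'|^2\le2|p|^2+2|p|+2 .
\]
This forces $|p|>1.1$. So the numerator vanishes near the singularity of the denominator. We may thus replace $G$ by a fixed radial Schwartz function $M$ with $\widehat M(p)=(|p|^2-1)^{-1}$ for $1.1\le|p|\le4$.

Take $\xi=(0,0,s)$ and $(\theta+\theta')/2=(\sqrt{1-s^2/4},0,0)$. Using the reflection in the first coordinate, we obtain
\[
4\pi W=\iint e^{-is(x_3+y_3)/2}\cos\!\Big(\sqrt{1-s^2/4}\,(x_1-y_1)\Big)\,q^\sharp(x)M(x-y)q^\sharp(y)\dd x\dd y .
\]
For $\nu\ge0$ we have $|\partial_\nu^j\cos(\sqrt\nu z)|\le C_j|z|^{2j}$. So the cosine is smooth up to $s=2$. The derivatives of $W$ in $s$ of order $j\le2n+2$ are bounded by
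\[
C\iint\big(1+|x|+|x-y|^2\big)^j\,|q^\sharp(x)|\,|M(x-y)|\,|q^\sharp(y)|\dd x\dd y
\le C\eta^2\int(1+|x|)^{j-4n}\dd x .
\]
The last integral is finite, because $j-4n\le2-2n<-3$.
\end{proof}

\section{Proof of invisibility}\label{sec:proof}

We now solve the equations $T_\ell=0$, show that the solution is rapidly decreasing, and sum the partial waves.

\begin{proof}[Proof of Theorem \ref{th:main}]
\textit{The fixed point.} Fix $n\ge15$ with $2n-2\ge N$. Let $\eta>0$ be small, and take the inner layer of Proposition \ref{prop:layer} with $\delta=\eta^2$. None of the constants below depends on this layer. For $\varphi_1,\varphi_2\in Y_n$ and $z\in\R^4$, put
\[
q_\sigma=\RR\varphi_\sigma+e_\sigma(z),\qquad q=(q_1,q_2).
\]
Let $T^\sigma_\ell$ and $N^\sigma_\ell$, $\ell\ge1$, be the quantities of Section \ref{sec:formula} for $q_\sigma$ and $t^\sigma$, and set $N_0^\sigma=0$. Consider the map
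\[
\Psi(\varphi_1,\varphi_2,z)=\big(\A[N^1],\ \A[N^2],\ z-\Gamma(q)\big)
\]
on the closed convex set
\[
\mathcal K=\{\|\varphi_1\|_{Y_n}\le\eta,\ \|\varphi_2\|_{Y_n}\le\eta,\ |z|\le C_0\eta\}.
\]
Here $C_0$ is fixed so that $|L(m(\RR\varphi_1),m(\RR\varphi_2))|\le(C_0-1)\eta$ on $\mathcal K$.

For small $\eta$, \eqref{eq:hyp} holds and Lemma \ref{lem:y} applies. We include $e_\sigma(z)$ in $q_\sigma^\flat$. Proposition \ref{prop:gain}, Lemma \ref{lem:y} and \eqref{eq:e} give
\[
\|\A[N^\sigma]\|_{Y_{n+1}}\le C\eta^2,\qquad|z-\Gamma(q)|\le(C_0-1)\eta+C\eta^2 .
\]
So $\Psi$ maps $\mathcal K$ into a compact subset of $\mathcal K$ when $\eta$ is small. Each $N^\sigma_\ell$, and also $\Gamma$, is continuous on $\mathcal K$. Since Legendre coefficients identify limits, compactness shows that $\Psi$ is continuous. Schauder's theorem provides a fixed point.

At the fixed point, $\Gamma(q)=0$ and $B_\ell(q_\sigma)=B_\ell(\RR\varphi_\sigma)=N_\ell^\sigma$ for $\ell\ge1$. In other words,
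\begin{equation}\label{eq:zero}
T^\sigma_\ell=0,\qquad\ell\ge1,\quad\sigma=1,2 .
\end{equation}

\textit{The coefficients.} The only smallness required in Proposition \ref{prop:gain} is \eqref{eq:hyp}, which does not involve $n$. Hence, for every $n'\geq n$, $\varphi_\sigma\in Y_{n'}$ implies $\varphi_\sigma=\A[N^\sigma]\in Y_{n'+1}$. By induction $\varphi_\sigma\in C^\infty(D)$, and so $q_\sigma\in\sh_b$.

Let $y$ be given by Lemma \ref{lem:y}. Define $\mu=(1+y_1)^{-2}$ and $\varepsilon=(1+y_2)^{-2}$ for $r\ge b$, and keep the inner layer for $r\le b$. These functions are positive. They are smooth across $r=b$ because $\Gamma(q)=0$, and $\varepsilon-1$ and $\mu-1$ are rapidly decreasing. By Lemma \ref{lem:R} and \eqref{eq:y}, $[\partial_r^jy]_{2n-2}\le C_j\eta$ for every $j$. This gives the inequality in the theorem when $\eta$ is small.

\textit{The fields.} Fix $\sigma$, and let $w_\ell$ be the solution of \eqref{eq:LS}. We claim that, for all $j$ and $k$,
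\begin{equation}\label{eq:decay}
|\partial_r^j(w_\ell-f_\ell)(r)|\le C_{j,k}(\ell+r)^{-k},\qquad r\ge b .
\end{equation}
From now on the constants may depend on the medium.

Write $w-f=(w-w^0)-K(qw^0)$. By \eqref{eq:w0}, \eqref{eq:K} and the rapid decrease of $q$, we have $\|w-f\|_0\le C_k(1+\ell)^{-k}$ for all $k$. This proves the case $j=0$ for $r\le(1+\ell)^2$. Next, \eqref{eq:LS}, \eqref{eq:T} and \eqref{eq:zero} give
\[
(w-f)(r)=\int_r^\infty\big(g(r)f(s)-f(r)g(s)\big)\,q(s)w(s)\dd s .
\]
For $r\ge(1+\ell)^2$ the kernel is bounded by an absolute constant, by \eqref{A:mod}. Since $|w(s)|\le Cs$, the case $j=0$ follows. By \eqref{A:f}, the product of $f_\ell$ with any rapidly decreasing function is also $O((\ell+r)^{-k})$. The differential equations for $w$ and $f$, with interpolation for the first derivatives, now give \eqref{eq:decay} for all $j$.

For the same reasons, $u_\ell=w_\ell/(1+y_\sigma)$ satisfies \eqref{eq:decay} in place of $w_\ell$. Its Cauchy data at $r=b$ are a multiple of those of $F$. Hence it extends inwards as an admissible solution of \eqref{eq:ode}. For large $\ell$ we have $\lambda\ge2\varepsilon\mu r^2$ on $r\le b$. Integrating \eqref{eq:mono} from the conductor, or from the origin, bounds the squared $L^2(\Omega\cap B_b)$ norm of the corresponding fields by $C(up)(b)$. This is $O(\ell^{-k})$ for all $k$.

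A plane wave is a sum of vacuum modes of the two types with radial functions $f_\ell$. Its coefficients grow polynomially in $\ell$. Replace each of these modes by the mode of the same type with radial function $u_\ell$. The new series converges in $L^2(\Omega\cap B_R)$ for every $R$, together with its curl. Its sum solves \eqref{eq:maxwell}, and in case (i) it satisfies the boundary condition. By \eqref{eq:decay}, it differs from the plane wave by a rapidly decreasing field.
\end{proof}

The solution just constructed is the physical one. In each mode the admissible solutions are the multiples of $u_\ell$, and no non-zero multiple is outgoing. So no other solution has an outgoing scattered field.

\begin{proof}[Proof of Theorem \ref{th:scalar}]
Take $\omega=1$, any $0<a<b$, $n=15$, and $\eta$ small. Let $V_0\in C_0^\infty(B_a)$ be real, radial and non-zero, with $|V_0|\le1$. It defines a sequence $(t_\ell)_{\ell\ge0}$ through the regular solutions of \eqref{eq:schr} with potential $V_0$.

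For large $\ell$ these solutions satisfy $ww'\ge0$ at $r=c$, uniformly in $V_0$, so \eqref{eq:crit} applies. The remaining $t_\ell$ tend to zero with $\|V_0\|_{L^\infty}$. We can therefore choose $V_0$ so that $t$ is $\eta^2$-small.

Let $q=\RR\varphi$. Apply Schauder's theorem to $\varphi\mapsto\A[N]$ on the ball of radius $\eta$ in $Y_n$, this time keeping $N_0$. As above, we obtain $q\in\sh_b$ with $T_\ell=0$ for all $\ell\ge0$, and \eqref{eq:decay} holds.

Put $V=V_0+q$. It is not zero, because $q$ vanishes on $B_b$. Continue each $w_\ell$ inwards as a regular solution, and replace $f_\ell$ by $w_\ell$ in \eqref{A:plane}. The series converges in $L^2_{\rm loc}$ as before. Its sum $\psi$ solves the equation, is smooth by elliptic regularity, and satisfies $\psi-e^{i\theta\cdot x}\in\sh(\R^3)$.
\end{proof}

\appendix
\section{Riccati--Bessel functions and Legendre polynomials}\label{apx}

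The classical formulas below can be found in \cite[Chapter 10]{DLMF}. We derive from them the uniform bounds used in Sections \ref{sec:formula} and \ref{sec:coating}.

\subsection{Classical formulas}
Let $j_\ell$ and $\mathsf y_\ell$ be the spherical Bessel functions, and put $f_\ell=rj_\ell$ and $g_\ell=-r\mathsf y_\ell$. They solve $-w''+\lambda r^{-2}w=w$, and $f'g-fg'=1$. Also $f_0=\sin r$ and $|f_\ell|\le r$. The explicit formulas for the spherical Hankel function and its modulus show that
\begin{equation}\label{A:mod}
f_\ell^2+g_\ell^2\ \text{ is non-increasing in } r,\qquad1\le f_\ell^2+g_\ell^2\le e^{\lambda/r}.
\end{equation}
As $\ell\to\infty$ with $r$ fixed, or as $r\to0$ with $\ell\ge1$ fixed,
\begin{equation}\label{A:asym}
f_\ell\sim\frac{r^{\ell+1}}{(2\ell+1)!!},\qquad
g_\ell\sim\frac{(2\ell-1)!!}{r^{\ell}},\qquad
\frac{rf_\ell'}{f_\ell}\sim\ell+1,\qquad
\frac{rg_\ell'}{g_\ell}\sim-\ell .
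\end{equation}
Let $r=|x|$ and $s=|y|$, and let $K_\ell(r,s)$ be the kernel of $K$. We use the expansions
\begin{align}
e^{i\theta\cdot x}&=\sum_{\ell\geq0}(2\ell+1)\,i^\ell\,\frac{f_\ell(r)}r\,P_\ell(\theta\cdot x/r),\label{A:plane}\\
\frac{\sin(|\xi|r)}{|\xi|r}&=\sum_{\ell\geq0}(2\ell+1)\frac{f_\ell(r)^2}{r^2}P_\ell(1-|\xi|^2/2),\qquad\xi\in D,\label{A:add}\\
\frac{\cos|x-y|}{|x-y|}&=\sum_{\ell\geq0}(2\ell+1)\frac{K_\ell(r,s)}{rs}P_\ell\Big(\frac{x\cdot y}{rs}\Big).\label{A:G}
\end{align}

\subsection{Uniform bounds}
Let $\ell\ge1$. The function $v=rf'/f$ satisfies $rv'=v-v^2+\lambda-r^2$ and $v(0)=\ell+1$. The right side is positive when $v=\ell/2$ and $r\le\ell/2$. Hence $v>\ell/2$ on $(0,\ell/2]$, and
\begin{equation}\label{A:f}
0<f_\ell(r)\le(r/s)^{\ell/2}f_\ell(s),\qquad0<r\le s\le\ell/2 .
\end{equation}
Taking $s=\ell/2$ gives $|f_\ell|\le r\,h^{\ell/2-1}$ for $\ell\geq2$.

Let $\zeta=x\cdot y/(rs)$. From \eqref{A:G} and $|P_\ell|\le1$,
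\[
|K_\ell(r,s)|\le\frac{rs}2\int_{-1}^1\frac{\mathrm d\zeta}{|x-y|}=\min(r,s).
\]
We deduce that
\begin{equation}\label{A:K}
|K_\ell(r,s)|\,h(s)^A\le r\,h(r)^A,\qquad0\le A\le\ell/2 .
\end{equation}
This is immediate if $h(s)\le h(r)$. Otherwise $r<s_0:=\min(s,\ell/2)$. Then $K_\ell(r,s)=K_\ell(s_0,s)f(r)/f(s_0)$ and $h(r)/h(s)=r/s_0$. If $A\le\ell/2-1$, \eqref{A:f} gives \eqref{A:K} at once. To cover the whole range, note that the right side of the equation for $v$ is still positive when $v=\ell/2+1$ and $r\le\ell/2$, since it equals $\ell^2-\ell^2/4+\ell/2-r^2$. So \eqref{A:f} holds with the exponent $\ell/2+1$, and
\[
|K_\ell(r,s)|\le s_0\,(r/s_0)^{\ell/2+1}\le r\,(r/s_0)^A .
\]

Finally, $Q_\ell(\xi)=P_\ell(1-|\xi|^2/2)$ is a polynomial of degree $2\ell$, bounded by $1$ on $D$. Markov's inequality for $P_\ell$, and Bernstein's inequality along segments contained in $D$, give
\begin{equation}\label{A:P}
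\|Q_\ell\|_{C^j(D)}\le C_j(1+\ell)^{2j},\qquad\|Q_\ell\|_{C^j(D')}\le C_j(1+\ell)^j .
\end{equation}

\end{document}
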